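# Vector bundles on smooth algebraic spaces over a Dedekind ring

Claude

*Autonomous unpublished manuscript*

*Mathematics Subject Classification:* 14A20, 14F06

**Abstract.** We prove that every smooth separated algebraic space of finite type over $\mathbf Z$, or over any Dedekind ring, has the resolution property, as does its quotient stack by any action of $GL_r$. We also show that, for a flat family over a Dedekind ring, this property can be tested fibre by fibre, using vector bundles defined on the total space.

## Introduction

In what follows $R$ is a Dedekind ring, possibly a field, and $K$ is its field of fractions. A vector bundle is a locally free sheaf of finite rank, and a subbundle is a locally split subsheaf.

A noetherian algebraic space or stack has the *resolution property* if every coherent sheaf on it is a quotient of a vector bundle. For regular separated schemes this is classical, because the complement of a dense affine open set supports a Cartier divisor. An algebraic space need not be covered by affine open sets, and we are concerned with the following case of a question of Totaro [To, Question 1].

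**Question.** *Does every smooth separated algebraic space of finite type over $R$ have the resolution property?*

Building on Thomason [Th], Totaro proved the property for orbifolds over a field whose coarse space is a separated scheme [To, Theorem 1.2]. Gross proved it for separated surfaces which are schemes [Gr1]. Mathur proved it for integral separated two-dimensional algebraic spaces over a field which are regular in codimension one [Ma]. Mathur and Schröer established it for reduced excellent separated schemes away from codimension three, with extensions to algebraic spaces [MS]. The Question is recorded as open in [MS], already in dimension three, and again in [AH].

By a *quotient stack over $R$* we always mean $\mathcal X=[X/G]$, where $X$ is a separated algebraic space of finite type over $R$ and $G=GL_r$. The case $r=0$ is that of an algebraic space. An open subset is *big* if its complement has codimension at least two.

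We begin with a criterion which allows arbitrary singularities.

**Theorem A.** *Let $\mathcal X$ be a quotient stack, flat over $R$. Assume that, on each fibre of $\mathcal X\to\operatorname{Spec}R$, every coherent sheaf is a quotient of the restriction of a vector bundle on $\mathcal X$. Then $\mathcal X$ has the resolution property.*

The assumption is clearly necessary. Our main result answers the Question in all dimensions.

**Theorem B.** *Every quotient stack which is smooth over $R$ has the resolution property. In particular, this holds for every smooth separated algebraic space of finite type over $\mathbf Z$, over a ring of algebraic integers, or over a discrete valuation ring.*

There are three immediate consequences.

1. Every coherent sheaf on such a stack has a finite resolution by vector bundles. Hence the Grothendieck groups of vector bundles and of coherent sheaves agree.
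2. Such a stack is the quotient of a quasi-affine scheme by some $GL_m$, by [To, Theorem 1.1].
3. A smooth separated Deligne–Mumford stack of finite type over $R$, with trivial stabilizers on a dense open subset of each fibre, has the resolution property. Indeed, it is a quotient stack by [EHKV, Theorem 2.18].

Our chief concern is mixed characteristic, where algebraic spaces cannot be avoided. For instance, a K3 surface may have a smooth proper model which is an algebraic space, but none which is a scheme [Mt, 5.2]. No ample line bundle on the closed fibre then lifts to the model.

To prove Theorem B we verify the assumption of Theorem A. Lemmas 1–3 show that the coherent sheaves on a single fibre are generated by the jets of one line bundle $M$. As in the example above, no power of $M$ need lift. Lemmas 4 and 5 show that, in characteristic $p$, some $M^{p^e}$ is nevertheless a quotient of a vector bundle on the total space, and that this is enough. For Theorem A we pass to a cover which trivializes all vector bundles and splits all their extensions, and we glue its closed fibre to its generic fibre.

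Several of the tools are borrowed. The use of frame bundles goes back to [Th] and [To], that of jets to [EHKV], and that of splitting torsors to Jouanolou [Jo]. Lemma 2 is a Newton iteration in the style of Tougeron [Tg]. Lemma 4 rests on elementary modifications, as in [La], and Lemma 5 on Frobenius roots of ideals, as in [BMS]. Lemma 6 is a form of Beauville–Laszlo gluing [BL]; formal gluing was applied to the resolution property in [MS].

We do not settle the case of regular algebraic spaces which are not smooth over the base. Remark 7 records what the method gives for them, and for other base rings.

## Proofs

We use freely that a quasi-coherent sheaf on a noetherian stack is the union of its coherent subsheaves. We also use that cohomology of quasi-coherent sheaves commutes with filtered colimits on a quasi-compact quasi-separated stack. If $W$ is a quasi-compact separated algebraic space and $S\subset B=\Gamma(W,\mathcal O_W)$ is multiplicative, we call $S^{-1}W=W\otimes_BS^{-1}B$ a *localization* of $W$.

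**Lemma 1.** *Let $\mathcal X$ be a quotient stack, $\mathcal C$ a class of vector bundles on it, and $q:W\to\mathcal X$ an affine morphism from a separated algebraic space. Assume that the inclusion of every coherent subsheaf into $q_*\mathcal O_W$ factors through a member of $\mathcal C$, and that some localization $S^{-1}W$ is affine.*

*Then every coherent sheaf $\mathcal F$ receives a map from a finite sum of duals of members of $\mathcal C$ which is surjective at all points of the image of $S^{-1}W$.*

*Proof.* The pullback of $\mathcal F$ to $S^{-1}W$ is generated by finitely many sections
$$\sigma\in\Gamma(W,q^*\mathcal F)=\Gamma(\mathcal X,\mathcal F\otimes q_*\mathcal O_W).$$
Each $\sigma$ comes from a section of $\mathcal F\otimes E$, for some map $e:E\to q_*\mathcal O_W$ with $E\in\mathcal C$. View this section as a map $\varphi:E^\vee\to\mathcal F$, and view $e$ as a section of $q^*E^\vee$. Then $\sigma=(q^*\varphi)(e)$. The sum of the maps $\varphi$ is thus surjective on $S^{-1}W$, and Nakayama's lemma concludes. ∎

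**Lemma 2.** *Let $\Omega$ be a field and $O=\Omega[[t]]$, where $t=(t_1,\dots,t_n)$. Let $f=(f_1,\dots,f_m)$ be homogeneous polynomials over $\Omega$ in $N+1$ variables, and let $s^0\in O^{N+1}$ satisfy $f(s^0)=0$. Assume that*
$$O^{n+1}\xrightarrow{\ T\ }O^{N+1}\xrightarrow{\ D\ }O^m$$
*is exact, where $D$ is the Jacobian matrix of $f$ at $s^0$ and $T(v)=v_0s^0+\sum_{i\ge1} v_i\,\partial s^0/\partial t_i$.*

*Then there is an integer $l$ with the following property. Let $A$ be an $\Omega$-algebra, complete and separated for the $\rho$-adic topology, where $\rho\in A$. Let $s\in A[[t]]^{N+1}$ satisfy*
$$f(s)=0,\qquad s\equiv s^0 \mod (\rho)+(t)^l.$$
*Then $s=u\cdot s^0(\psi)$ for a unit $u\in A[[t]]$ and some $\psi\in A[[t]]^n$ with $\psi\equiv t \bmod (\rho)+(t)^2$.*

*Proof.* Let $\varphi:O^a\to O^b$ be any $O$-linear map. We first construct an $\Omega$-linear map $\sigma_\varphi:O^b\to O^a$ which satisfies $\varphi\sigma_\varphi\varphi=\varphi$ and lowers the $t$-adic order by a bounded amount.

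In each degree $d$, choose elements of $\operatorname{Im}\varphi$ of order $d$ whose initial forms are a basis of $\operatorname{gr}^d\operatorname{Im}\varphi\subset\operatorname{gr}^dO^b$. Complete them to a topological basis of $O^b$ by homogeneous elements. By the Artin–Rees lemma, the chosen elements of order $d$ have preimages of order at least $d-c$, with $c$ independent of $d$. Let $\sigma_\varphi$ send them to these preimages, and the other basis elements to zero.

Put $h=\sigma_T(1-\sigma_DD)$ and $h'=\sigma_D$. Exactness gives
$$Th+h'D=1.\tag{1}$$
Fix $c\ge1$ such that $h$ and $h'$ lower the order by at most $c$. The coefficient of $t^\alpha$ in $h(\delta)$ or $h'(\delta)$ is then a linear combination of the coefficients of $\delta$ of degree at most $|\alpha|+c$. The same formulas define $h$ and $h'$ over $A[[t]]$, and (1) remains true.

Take $l=2c+1$. Let $I_d\subset A[[t]]$ be the ideal generated by the $\rho^jt^\alpha$ with $lj+|\alpha|\ge d$. This filtration is multiplicative, complete and separated, and $h,h'$ map vectors with entries in $I_d$ to vectors with entries in $I_{d-c}$.

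Write $s=s^0+\delta$ with $\delta\equiv0 \bmod I_d$ and $d\ge l$. Taylor's formula for $f(s)=0$ gives $D\delta\equiv 0\bmod I_{2d}$. Put $v=h(\delta)$. By (1),
$$v\equiv0 \bmod I_{d-c},\qquad \delta-Tv\equiv 0\bmod I_{2d-c}.$$
Since $d-c\geq 2$, the substitution $t_i\mapsto t_i-v_i$ is a filtered automorphism of $A[[t]]$ which induces the identity on the graded ring. Set
$$s'=(1-v_0)\,s(t_1-v_1,\dots,t_n-v_n).$$
Then $f(s')=0$ by homogeneity. The substitution changes $\delta$ only by terms in $I_{2d-c-1}$, so
$$s'\equiv s^0+\delta-Tv\equiv s^0 \mod I_{2d-2c}.$$

As $2d-2c\ge d+1$, we may iterate, and both the units and the automorphisms converge. In the limit $s^0=u'\theta(s)$, where $u'$ is a unit and $\theta$ is a filtered automorphism with $\theta(t)\equiv t \bmod I_2$. Applying $\theta^{-1}$ proves the lemma. ∎

We now introduce jets. Let $\mathcal X=[X/G]$, with $X$ smooth of pure relative dimension $n$ over $R$. We identify sheaves on $\mathcal X$ with $G$-linearized sheaves on $X$, and write $\mathcal U$ for the bundle given by the standard representation of $G$. If $E$ is a vector bundle on $\mathcal X$, so is its bundle $J^l(E)$ of principal parts of order $l$ on $X/R$. The functor $J^l$ is exact and commutes with base change.

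Fix a line bundle $M$ on $\mathcal X$ and an integer $l\ge1$. For an $R$-algebra $A$, let $P_l(A)$ be the set of pairs $(\varphi,\tau)$, where
$$\varphi:\operatorname{Spec}A[t]/(t)^{l+1}\to X$$
has invertible differential along $t=0$, and $\tau$ is a trivialization of $\varphi^*M$. Then $P_l\to\mathcal X$ is a torsor under $G\times H_l$. Here $H_l$ is the smooth affine group of changes of trivialization and of coordinates fixing the origin.

The vector bundles associated with representations of the groups $G\times H_l$ will be called the *jet bundles of $M$*. The bundle $\mathcal U\oplus J^l(M)$ comes from a faithful representation. Over a field, [Wa, 3.5] therefore gives:

$(*)$ *Every jet bundle of $M$ is a quotient of a subbundle of a finite sum of tensor products of copies of $\mathcal U\oplus J^l(M)$ and its dual, for some $l$.*

Over a field, call $M$ *almost very ample* if some sections $s_0,\dots,s_N\in H^0(X,M)$ generate $M$ on a big open subset $X^0\subset X$ and define an immersion $X^0\to\mathbf P^N$. The sections are not required to be $G$-invariant. Positive powers of such an $M$ are again almost very ample.

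**Lemma 3.** *Let $\mathcal X=[X/G]$ be a quotient stack over a field $k$, with $X$ smooth of pure dimension $n$.*

1. *There is an almost very ample line bundle on $\mathcal X$.*
2. *If $M$ is almost very ample, every coherent sheaf on $\mathcal X$ is a quotient of a jet bundle of $M$.*

*Proof.* By Chow's lemma [St, 088U], the blow-up of $X$ in some nowhere dense centre is quasi-projective. Since $X$ is regular, this blow-up is an isomorphism over a big open subset. A very ample line bundle on that subset extends to $X$, together with its sections.

Next, $X$ is open in the total space of the bundle $\mathcal U^{\oplus r}$ over $\mathcal X$. On a regular stack, a line bundle extends from any open substack, as the double dual of a coherent extension. Moreover, a line bundle on the total space of a vector bundle over a regular stack is pulled back from the base. So our line bundle descends to $\mathcal X$, which proves the first assertion.

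For the second, put $P=\varprojlim P_l$. This is a quasi-compact separated algebraic space, affine and surjective over $\mathcal X$. Its sheaf of algebras is associated with the regular representation, so it is a filtered union of jet bundles. Let $\mathbf A$ be the infinite-dimensional affine space with $\mathbf A(A)=A[[t]]^{N+1}$. Expanding $s_0,\dots,s_N$ by means of $(\varphi,\tau)$ defines a morphism
$$\iota:P\to\mathbf A .$$
By Lemma 1 and the quasi-compactness of $\mathcal X$, it suffices to prove that
$$P_z=P\times_{\mathbf A}\operatorname{Spec}\mathcal O_{\mathbf A,z}$$
is affine for every $z$ in the image of $\iota$.

Let $f$ be a system of homogeneous generators of the ideal of the closure of $X^0$ in $\mathbf P^N$. Every expansion $s$ satisfies $f(s)=0$.

A point of $P$ with values in an algebraically closed field $\Omega$ gives a morphism $\varphi:\Delta=\operatorname{Spec}\Omega[[t]]\to X$. It identifies $\Omega[[t]]$ with a completed local ring of an étale chart of $X_\Omega$, so it is flat. Hence $\Delta^0=\varphi^{-1}(X^0)$ is big in $\Delta$.

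*Step 1: $\iota$ is universally injective.* Consider two $\Omega$-points with the same expansion. Their morphisms $\varphi$ agree at the generic point of $\Delta$, because $X^0\to\mathbf P^N$ is an immersion. They agree on $\Delta$ because $X$ is separated. The trivializations then agree because the expansion is not zero.

*Step 2: the expansion $s^0$ of an $\Omega$-point satisfies the assumption of Lemma 2.* The vector $s^0$ maps $\Delta^0$ into the punctured cone over $X^0$, which is smooth and open in the zero scheme of $f$. On $\Delta^0$, the kernel of $D$ is therefore the pullback of the tangent bundle of this cone. The vectors $s^0,\partial s^0/\partial t_1,\dots,\partial s^0/\partial t_n$ form a basis of it.

Thus any $\delta\in\ker D$ equals $Tv$ for a vector $v$ of functions on $\Delta^0$. These functions extend to $\Delta$, since $\Delta^0$ is big and $\Delta$ is normal.

*Step 3.* Let $V\supset k$ be a valuation ring with algebraically closed field of fractions, and let $s\in\mathbf A(V)$. Assume that $P_V=P\times_{\mathbf A}\operatorname{Spec}V$ has a point $\eta$ over the generic point of $\operatorname{Spec}V$; in particular $f(s)=0$. *We claim that every point of $P_V$ is a specialization of $\eta$.*

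The map $P_V\to\operatorname{Spec}V$ is injective by Step 1. Every point of the spectral space $|P_V|$ has a maximal generization. So it suffices to show that a point $y$ lying over a prime $\mathfrak q\ne0$ has a generization other than itself. We may assume that $\mathfrak q$ is the maximal ideal.

Let $\kappa$ be a maximal subfield of $V$ containing $k$. It is algebraically closed, and any element of $V$ with residue transcendental over $\kappa$ would enlarge it. So $\kappa\simeq V/\mathfrak q$. The reduction $s^0\in\kappa[[t]]^{N+1}$ of $s$ is the expansion of a point $(\varphi,\tau)\in P(\Omega)$, for some algebraically closed $\Omega\supset\kappa$.

Let $l$ be given by Step 2 and Lemma 2. Choose a nonzero $\rho\in\mathfrak q$ dividing the finitely many coefficients of $s-s^0$ of degree less than $l$. Let $A$ be the $\rho$-adic completion of $V\otimes_\kappa\Omega$. The element $\rho$ is a nonzerodivisor in $V\otimes_\kappa\Omega$, hence in $A$.

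Lemma 2 gives $s=u\cdot s^0(\psi)$ over $A$. The Jacobian matrix of $\psi$ at $t=0$ is invertible, being the identity modulo $\rho$. Pulling back $(\varphi,\tau)$ by $t\mapsto\psi$ and rescaling $\tau$, we obtain an $A$-point of $P$ with expansion $s$. This is a morphism $\operatorname{Spec}A\to P_V$.

The kernel of the natural map $A\to\Omega$ lies over $\mathfrak q$, so it maps to $y$. A minimal prime contained in this kernel does not contain $\rho$. Its image is the required generization.

*Step 4: $P_z\to\operatorname{Spec}\mathcal O_{\mathbf A,z}$ is universally closed.* We check the existence part of the valuative criterion, in which extensions of valuation rings are allowed [St, 03KA]. Let $\mathcal O_{\mathbf A,z}\to V$ be a map to a valuation ring whose generic point lifts to $P$. We may assume that the field of fractions of $V$ is algebraically closed.

Choose a valuation ring of the residue field of $V$ which dominates the image of $\mathcal O_{\mathbf A,z}$, and let $V'\subset V$ be its preimage. Then $V'$ is a valuation ring, $V$ is a localization of it, and the closed point of $\operatorname{Spec}V'$ maps to $z$. Hence $P_{V'}$ has a point over this closed point, and by Step 3 it is a specialization of $\eta$.

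Lift this specialization to an étale chart and realize it by a valuation ring $V''$. Then $V''$ is a faithfully flat extension of $V'$, with a morphism $\operatorname{Spec}V''\to P_{V'}$. Localizing $V''$ at a prime over the centre of $V$ gives the desired lift. It agrees with the given generic point by Step 1.

Finally, a separated, universally closed morphism of algebraic spaces with affine fibres is integral [Ry, Theorem 8.5]. Our fibres are separated algebraic spaces with at most one point, so they are affine schemes. Thus $P_z$ is affine. ∎

In the next two lemmas $\mathcal X$ is flat over $R$, and $\mathcal X_0=[X_0/G]$ is its fibre over a nonzero prime $\mathfrak p$. A coherent sheaf on $\mathcal X_0$ will be called *reachable* if it is a quotient of the restriction $E_0$ of a vector bundle $E$ on $\mathcal X$.

**Lemma 4.** *Finite sums, tensor products, quotients, subbundles and duals of reachable vector bundles are reachable. If $\mathcal X$ is smooth over $R$ and $Q$ is a reachable vector bundle, then $J^l(Q)$ is reachable.*

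*Proof.* The assertion is clear for sums, tensor products and quotients.

Let $N\subset E_0$ be a subbundle, and let $E'$ be the kernel of $E\to E_0/N$. Locally on a smooth chart, write $E=E_1\oplus E_2$ with $E_1$ lifting $N$. Then $E'=E_1\oplus\mathfrak pE_2$, which is locally free by flatness. As $E'$ maps onto $N$, the bundle $N$ is reachable.

Now let $Q$ be a locally free quotient of $E_0$. A subbundle of $Q$ is a quotient of its preimage, which is a subbundle of $E_0$. The dual $Q^\vee$ is a subbundle of $E_0^\vee$. In the smooth case, $J^l(Q)$ is a quotient of the restriction of $J^l(E)$. ∎

**Lemma 5.** *Assume that $\mathcal X$ is smooth over $R$ and that $k=R/\mathfrak p$ has characteristic $p>0$. Let $M$ be a line bundle on $\mathcal X_0$ which is generated by $H^0(X_0,M)$ on a big open subset of $X_0$. Then $M^{p^e}$ is reachable for some $e$.*

*Proof.* For $q=p^e$ and an ideal $\mathfrak a$, let $\mathfrak a^{[q]}$ be the ideal generated by the $q$-th powers of the elements of $\mathfrak a$. Let $\mathcal I$ be the ideal of the diagonal in $X_0\times_kX_0$, and let $\mathrm{pr}_1,\mathrm{pr}_2$ be the projections from the subspace defined by $\mathcal I^{[q]}$. For a vector bundle $N$ on $\mathcal X_0$ put
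$$J^{[q]}(N)=\mathrm{pr}_{1*}\mathrm{pr}_2^*N.$$
This is a vector bundle on $\mathcal X_0$, and it is a quotient of $J^l(N)$ for large $l$.

There is a canonical isomorphism $\mathrm{pr}_1^*M^q\simeq\mathrm{pr}_2^*M^q$, which matches the $q$-th powers of local generators of $M$. A map $\sigma:N\to M^q$ is a section of $N^\vee\otimes M^q$. Its pullback by $\mathrm{pr}_2$ is therefore a section of $J^{[q]}(N^\vee)\otimes M^q$, that is, a map
$$\sigma':J^{[q]}(N^\vee)^\vee\longrightarrow M^q.$$
This construction is canonical, hence $G$-equivariant. By Lemma 4, the source of $\sigma'$ is reachable if $N$ is.

We compute the image of $\sigma'$ over $\bar k$. In étale local coordinates $t$, the ring $\mathcal O$ is free over its subring $\mathcal O^q$ of $q$-th powers, with basis $t^\alpha$, $0\le\alpha_i<q$. Write a local component of $\sigma$ as $g=\sum g_\alpha^qt^\alpha$. In $\mathcal O\otimes_{\mathcal O^q}\mathcal O$ we have
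$$1\otimes g=\sum_\alpha g_\alpha^q\otimes t^\alpha,$$
so the $g_\alpha^q$ are the components of $\sigma'$. Thus the image of $\sigma'$ has the form $\mathfrak c^{[q]}M^q$, and it contains the image of $\sigma$.

Frobenius is faithfully flat, so $\mathfrak a^{[q]}\subset\mathfrak c^{[q]}$ implies $\mathfrak a\subset\mathfrak c$. In particular the ideal $\mathfrak c$ is unique, and hence globally defined.

Choose a finite-dimensional $G$-submodule $L\subset H^0(X_0,M)$ which generates $M$ on a big open subset, and let $\sigma_0:L\otimes\mathcal O\to M$ be the evaluation map. The representation $L$ is a subquotient of a sum of tensor products of the standard representation and its dual. So $L\otimes\mathcal O$ is reachable by Lemma 4. Taking $q=p^e$, define inductively
$$\sigma_e=(\sigma_{e-1}^{\otimes p})'.$$
Each $\sigma_e$ maps a reachable vector bundle to $M^{p^e}$. We show that it is surjective for large $e$, which may be checked over $\bar k$.

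Write the image of $\sigma_e$ as $\mathfrak b_e^{[p^e]}M^{p^e}$. The computation above gives
$$\mathfrak b_e^{[p^e]}\supset\bigl(\mathfrak b_{e-1}^{[p^{e-1}]}\bigr)^p=\bigl(\mathfrak b_{e-1}^{\,p}\bigr)^{[p^{e-1}]},$$
and therefore
$$\mathfrak b_e^{[p]}\supset\mathfrak b_{e-1}^{\,p}\supset\mathfrak b_{e-1}^{[p]}.$$
So the ideals $\mathfrak b_e$ increase, and their stable value $\mathfrak b$ satisfies $\mathfrak b^p=\mathfrak b^{[p]}$. By induction, $\mathfrak b^{q}=\mathfrak b^{[q]}$ for every power $q$ of $p$.

Suppose that $\mathfrak b\neq\mathcal O$, and localize a chart at a minimal prime of $\mathfrak b$. This prime has height $h\ge2$, because $\mathfrak b\supset\mathfrak b_0$. The ideals $\mathfrak b^q=\mathfrak b^{[q]}$ have a bounded number of generators, so the lengths of $\mathfrak b^q/\mathfrak b^{q+1}$ are bounded. But for large $q$ these lengths are given by a polynomial in $q$ of degree $h-1\ge1$. This contradiction shows that $\mathfrak b=\mathcal O$. ∎

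We can now deduce Theorem B from Theorem A.

*Proof of Theorem B.* The connected components of $X$ are $G$-stable, so we may assume that $X$ has pure relative dimension. We check the assumption of Theorem A on three kinds of fibres.

(1) *The generic fibre.* Take an almost very ample line bundle on $\mathcal X_K$. Since $\mathcal X$ is regular, it extends to a line bundle $M$ on $\mathcal X$. Every finite-dimensional representation of the generic fibre of a flat affine group scheme over $R$ contains a stable $R$-lattice [Se, §§1–2]. Hence every jet bundle of $M_K$ is the restriction of a jet bundle of $M$, and Lemma 3 applies.

(2) *A closed fibre of characteristic $p$.* By Lemmas 3 and 5, $\mathcal X_0$ carries a reachable, almost very ample line bundle. By Lemma 4 and $(*)$, all its jet bundles are reachable. By Lemma 3, so is every coherent sheaf on $\mathcal X_0$.

(3) *A closed fibre of characteristic zero.* The ring $R_{\mathfrak p}$ is a regular $\mathbf Q$-algebra, hence a filtered colimit of smooth $\mathbf Q$-algebras [Po]. So
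$$\mathcal X\otimes_RR_{\mathfrak p}=\mathcal X'\otimes_AR_{\mathfrak p}$$
for a smooth $\mathbf Q$-algebra $A$ and a quotient stack $\mathcal X'=[X'/G]$ which is smooth over $A$. We may take $X'$ of pure dimension. Let $g$ be the projection to $\mathcal X'$; it is an affine morphism. Regard $\mathcal X'$ as a stack over $\mathbf Q$, and choose an almost very ample line bundle $M'$ on it.

The bundle $g^*\Omega^1_{X'/\mathbf Q}$ is an extension of $\Omega^1_{X/R}$ by a trivial bundle. Hence $g^*J^l(M')$, with principal parts taken over $\mathbf Q$, is an iterated extension of the bundles $\operatorname{Sym}^i\Omega^1_{X/R}\otimes g^*M'$. These extend to $\mathcal X$, because $\mathcal X$ is regular.

An extension of two bundles which extend to $\mathcal X$ also extends. Indeed, its class does so after multiplication by an element of $R\setminus\mathfrak p$, and this multiplication does not change the middle term. So $g^*J^l(M')$ extends to $\mathcal X$.

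By Lemma 4 and $(*)$, the pullback to $\mathcal X_0$ of every jet bundle of $M'$ is reachable. Let $g_0:\mathcal X_0\to\mathcal X'$ be the restriction of $g$. As $g_0$ is affine, a coherent sheaf $\mathcal F$ on $\mathcal X_0$ is a quotient of $g_0^*\mathcal F'$ for some coherent $\mathcal F'\subset g_{0*}\mathcal F$. Lemma 3, applied to $\mathcal F'$, shows that $\mathcal F$ is reachable. ∎

It remains to prove Theorem A. For this we need one general fact about gluing.

**Lemma 6.** *Let $Z$ be a quasi-compact separated algebraic space with $H^1(Z,\mathcal O_Z)=0$. Put $B=\Gamma(Z,\mathcal O_Z)$, and let $\pi\in B$ be a nonzerodivisor on $\mathcal O_Z$. Assume that the closed subspace $V(\pi)$ is affine and that its complement $Z_\pi$ is quasi-affine. Then $Z_g$ is affine for some $g\in1+\pi B$.*

*Proof.* The spaces $V(\pi^m)$ are thickenings of an affine scheme, so they are affine. Since $H^1(Z,\mathcal O_Z)=0$, we get
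$$V(\pi^m)=\operatorname{Spec}B/\pi^m.\tag{2}$$

Choose $h_1,\dots,h_a\in\pi B$ such that the open sets $Z_{h_i}$ are affine and cover $Z_\pi$. Then $\pi^m$ is a section of the ideal sheaf $(h_1,\dots,h_a)\mathcal O_Z$ for some $m$. Restricting to $V(\pi^{m+1})$ and using (2), we find
$$\pi^m\in(h_1,\dots,h_a)B+\pi^{m+1}B.$$
Thus $\pi^mg\in(h_1,\dots,h_a)B$ for some $g\in1+\pi B$. Replace $Z$ by $Z_g$; this preserves (2). Now the $h_i$ generate the unit ideal of $B[1/\pi]$, so $Z_\pi$ is affine.

Let $\mathcal F$ be a quasi-coherent sheaf on $Z$, and put $C=R\Gamma(Z,\mathcal F)$, a complex with bounded cohomology. Let $N$ be the cone of
$$C\otimes^L_B\mathcal O_Z\longrightarrow\mathcal F.$$
The formation of $C$ commutes with inverting $\pi$. As $\pi$ is a nonzerodivisor, it also commutes with derived restriction to $V(\pi)$. Both $Z_\pi$ and $V(\pi)$ are affine, with rings $B[1/\pi]$ and $B/\pi$. Hence
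$$N[1/\pi]=0,\qquad N\otimes^L\mathcal O_Z/\pi=0.$$
The second equality says that $\pi$ acts invertibly on $N$, so the first gives $N=0$.

Suppose that the highest nonzero cohomology group $H=H^j(C)$ has degree $j>0$. Since $N=0$, we have $H\otimes_B\mathcal O_Z=0$. Since $Z_\pi$ is affine, $H$ is a filtered union of modules killed by powers of $\pi$. So (2) gives
$$H=\Gamma(Z,H\otimes_B\mathcal O_Z)=0,$$
a contradiction. Thus quasi-coherent sheaves on $Z$ have no higher cohomology, and $Z$ is affine by Serre's criterion for algebraic spaces [St, 07V6]. ∎

**Theorem A.** *Let $\mathcal X$ be a quotient stack, flat over $R$, such that every coherent sheaf on every fibre is a quotient of the restriction of a vector bundle on $\mathcal X$. Then every coherent sheaf $\mathcal F$ on $\mathcal X$ is a quotient of a vector bundle.*

*Proof.* We may assume that $\mathcal X$ is connected. By quasi-compactness it suffices to find, for each point $x$, a map from a vector bundle to $\mathcal F$ which is surjective at $x$. If $x$ lies in the generic fibre, we take a surjection $E_K\to\mathcal F_K$ and clear denominators. So let $x$ lie over a nonzero prime $\mathfrak p$.

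Call a quasi-coherent sheaf on $\mathcal X$ *approximable* if every map to it from a coherent sheaf factors through a vector bundle. This property is preserved by filtered colimits and by tensor products. Consider two kinds of smooth affine surjective morphisms to $\mathcal X$.

* The frame bundle of a vector bundle $E$ of rank $m$. Its algebra is the colimit over $j$ of $\operatorname{Sym}((E^\vee)^{\oplus m})\otimes(\det E)^j$, along multiplication by the determinant.
* The torsor of splittings of an extension $0\to E\to E'\to\mathcal O\to0$, where $E$ is a vector bundle. Its algebra is the colimit of the bundles $\operatorname{Sym}^j(E'^\vee)$.

Both algebras are approximable. Let $q:W\to\mathcal X$ be the fibre product of all these morphisms, with one factor for each isomorphism class of bundles and of extensions. Then $q$ is affine and faithfully flat, and $\mathcal A=q_*\mathcal O_W$ is approximable. The frame bundle of $\mathcal U$ is $X$, so $W$ is affine over $X$. It is therefore a quasi-compact separated algebraic space.

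We claim that $H^1(W,\mathcal O_W)=H^1(\mathcal X,\mathcal A)$ vanishes. Any class in this group is the image of some $\xi\in H^1(\mathcal X,E)$ under a map $E\to\mathcal A$, where $E$ is a vector bundle. This map factors as
$$E\to E\otimes\mathcal A\to\mathcal A.$$
The image of $\xi$ in $H^1(\mathcal X,E\otimes\mathcal A)=H^1(W,q^*E)$ is zero, since the corresponding extension splits on $W$. This proves the claim.

Next, let $W_s$ be the fibre of $W$ over a point $s\in\operatorname{Spec}R$, and let $q_s:W_s\to\mathcal X_s$ be the projection. A quasi-coherent sheaf $\mathcal G$ on $W_s$ is a quotient of $q_s^*q_{s*}\mathcal G$. By assumption, $q_{s*}\mathcal G$ is a quotient of a sum of restrictions of vector bundles on $\mathcal X$, and these become trivial on $W$. So $\mathcal G$ is globally generated.

A quasi-compact quasi-separated algebraic space on which all quasi-coherent sheaves are globally generated is a quasi-affine scheme [Gr2, Introduction and §3]. Hence every fibre $W_s$ is quasi-affine.

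Put $W'=W\otimes_RR_{\mathfrak p}$, and let $\pi$ be a uniformizer of $R_{\mathfrak p}$. It is a nonzerodivisor on $W'$ by flatness, and $H^1(W',\mathcal O)=0$. Choose a point $w$ of the closed fibre of $W'$ over $x$. On that fibre, choose a global function whose nonvanishing locus is an affine neighbourhood of $w$. By the vanishing of $H^1$, it lifts to a function $f$ on $W'$.

The space $Z=W'_f$ satisfies the assumptions of Lemma 6. So $Z_g$ is affine for some $g\equiv1\bmod\pi$. This affine scheme contains $w$ and is a localization of $W$. Lemma 1, applied to the class of all vector bundles, now gives a map to $\mathcal F$ which is surjective at $x$. ∎

**Remark 7.** The resolution property also holds for:

1. smooth quotient stacks over a noetherian ring $A$ which is flat over a Dedekind ring $R$ with geometrically regular fibres, for instance over any regular ring containing a field or any unramified regular local ring;
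2. regular separated algebraic spaces, flat and of finite type over $R$, whose fibres are quasi-projective schemes with arbitrary singularities.

*Proof.* In the first case, $A$ is a filtered colimit of smooth $R$-algebras by Popescu's theorem [Po]. The stack is then affine over a smooth quotient stack over $R$, to which Theorem B applies. The resolution property passes to the source of an affine morphism, by the argument at the end of case (3) above.

In the second case, an ample line bundle on the generic fibre extends to the total space by regularity. On a closed fibre, a very ample line bundle is a quotient of a trivial bundle, so it is reachable. By Lemma 4 its negative powers are reachable, and hence so is every coherent sheaf on that fibre. Theorem A applies. ∎
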